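\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true, citecolor=blue, urlcolor=blue, linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\ang}[1]{\langle #1 \rangle}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\cert}{\mathrm{cert}}
\newcommand{\AQ}{\widetilde{\mathrm{Q}}}
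\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator*{\bbE}{\mathbb{E}}

\title{The asymptotic spectrum of rank methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rank method maps tensors linearly to matrices and uses matrix rank to obstruct restrictions. Flattenings, Strassen's equations, Koszul and Young flattenings, and non-commutative rank all have this form. The known barriers limit what such methods can prove about tensor rank. They do not say what the methods measure when two arbitrary tensors are compared.

We answer this question for $3$-mode tensors in every characteristic. Some sequence of rank methods gives an exponential obstruction to an asymptotic restriction if and only if one of the edge support functionals, recently studied by Alman, Li and Pratt, gives an obstruction. Thus the edge of Strassen's asymptotic spectrum is exactly the part that rank methods can see. We deduce this from a statement about a single copy: on a tensor $T$ with modes of dimension $n$, every rank method, of any size, attains its value up to a factor $n^{o(1)}$ on a matrix--vector multiplication tensor that is a restriction of $T$. In characteristic zero the conclusion extends to nonlinear methods of degree $o(\log n)$.

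Several barriers follow, each with the optimal exponent. Rank methods certify slice rank up to $\Theta(\sqrt n)$, the support functional $\zeta^\theta$ up to $n^{1-\min\theta+o(1)}$, and asymptotic subrank up to $n^{2/3+o(1)}$. The last exponent is the one Strassen proved in 1988. The proof combines a pinning argument for families of subspaces with a regularity lemma for tensors.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an infinite field $\bbF$. For $3$-mode tensors $S$ and $T$ over $\bbF$, we write $S\le T$ if $S$ is a \emph{restriction} of $T$, that is, if it arises by applying a linear map to each mode of $T$. Three matrices suffice to prove such a relation. Refuting it requires an obstruction, and this paper is about the most widely used kind.

\paragraph{Rank methods.}
A \emph{rank method} is a linear map $L$ from a space of tensors $U_0\otimes V_0\otimes W_0$ to a space of matrices. We place no bound on any of the dimensions. The \emph{value} of $L$ on a tensor $T$ is
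\[
 \mu_L(T)\coloneq\max\{\rk L(X) : X\in U_0\otimes V_0\otimes W_0,\ X\le T\}.
\]
If $\mu_L(S)>m\,\mu_L(T)$, then $S$ is not a restriction of the direct sum $m\odot T$ of $m$ copies of $T$. When $T$ is a single product, this is the usual way to bound tensor rank from below. Strassen's equations \cite{Str83} and Koszul flattenings \cite{LO15} are examples. Commutative rank and the blow-ups that compute non-commutative rank \cite{FR04} are rank methods as well.

\paragraph{Asymptotic spectrum.}
We write $S\lesssim T$ if $S^{\otimes N}\le 2^{o(N)}\odot T^{\otimes N}$. Strassen \cite{Str88} found a complete set of obstructions to this relation: it holds exactly when $\phi(S)\le\phi(T)$ for every \emph{spectral point} $\phi$, meaning every normalized, monotone, additive and multiplicative functional. His candidates for spectral points were the support functionals $\zeta^\theta$, indexed by the triangle $\Theta$ of probability distributions on the three modes \cite{Str91}. Over $\bbC$ they are spectral points, by work of Christandl, Vrana and Zuiddam \cite{CVZ23} and of Sakabe, Do\u{g}an and Walter \cite{SDW26}. For asymptotic slice rank in positive characteristic, see Barez \cite{Bar26}. Points of a different kind have recently been announced in connection with the exponent of matrix multiplication; see \cite{OAI26} and the account in \cite{BT26}.

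\paragraph{The edge.}
Alman, Li and Pratt \cite{ALP26} showed that the functionals $\zeta^\theta$ with $\theta$ on the boundary $\partial\Theta$ are special. They are spectral points over every field. They are determined among all spectral points by their values on matrix multiplication. They can also be computed in polynomial time, from Harder--Narasimhan filtrations. We call them the \emph{edge functionals}.

These arguments rest on ranks of matrices, and it is natural to ask whether a cleverer choice of matrices would reach the interior of $\Theta$. A related question concerns the asymptotic subrank $\AQ$, the pointwise minimum of the spectrum. From the fact that a generic $n\times n\times n$ tensor has a slice of full rank in each direction, Strassen deduced $\AQ\ge n^{2/3}$ \cite{Str88}. The upper bound from slice rank is $n$. Could other rank conditions give a better exponent?

\paragraph{Limitations of previous work.}
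Efremenko, Garg, Oliveira and Wigderson \cite{EGOW18} proved that a rank method cannot show that an $n\times n\times n$ tensor has rank above $8n$. This was sharpened in \cite{GMOW19}, and the cactus barrier \cite{Gal17} explains it geometrically. These results compare a tensor with a diagonal one and bound the answer in terms of the dimension. They do not address the two questions above, both of which concern values smaller than $n$. They also do not describe which pairs of tensors rank methods can separate.

\subsection{Our results}

\paragraph{Duality for rank methods.}
Our main theorem is an analogue of Strassen duality in which the obstructions are limited to rank methods. The method may be chosen afresh for each tensor power.

\begin{theorem}[see Theorem~\ref{thm:duality}]\label{thm:duality-intro}
For nonzero tensors $S$ and $T$, the following are equivalent.
\begin{enumerate}
\item $\zeta^\theta(S)\le\zeta^\theta(T)$ for every $\theta\in\partial\Theta$.
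\item There is a sequence $\kappa_N=2^{o(N)}$ such that $\mu_L(S^{\otimes N})\le\kappa_N\,\mu_L(T^{\otimes N})$ for every $N$ and every rank method $L$.
\end{enumerate}
The spectral points that are monotone for this relation are exactly the edge functionals.
\end{theorem}

By \cite{ALP26}, everything that rank methods can say about the powers of $T$ at the exponential scale is therefore encoded in three Harder--Narasimhan filtrations, which can be found in polynomial time.

\paragraph{A single copy.}
A \emph{matrix--vector tensor} is a matrix multiplication tensor with one of its three dimensions equal to $1$. These tensors turn out to be complete for rank methods, even without taking powers.

\begin{theorem}[see Theorem~\ref{thm:oneshot}]\label{thm:oneshot-intro}
Let $T$ be a nonzero tensor with flattening ranks at most $n$, where $n\ge2$. For every rank method $L$ there is a matrix--vector tensor $M\le T$ with
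\[ \mu_L(T)\le 2^{O(\sqrt{\log n})}\,\mu_L(M). \]
The implied constant is absolute.
\end{theorem}

Conversely, each matrix--vector restriction is detected by a rank method (Lemma~\ref{lem:detect}). So, up to a factor $n^{o(1)}$, the values of all rank methods on $T$ carry the same information as the list of matrix--vector restrictions of $T$.

One ingredient is a decomposition that holds for every tensor and does not mention rank methods.

\begin{theorem}[informal, see Theorem~\ref{thm:regularity}]
Every $n\times n\times n$ tensor is a sum of $n^{o(1)}$ restrictions of itself, each of which restricts to every matrix--vector tensor that fits inside its own format with a margin of $n^{o(1)}$.
\end{theorem}

\paragraph{What can be certified.}
For a monotone tensor parameter $f$, put
\[
 f^{\cert}(T)\coloneq\inf\{f(S) : \mu_L(S)\ge\tfrac13\mu_L(T)\text{ for every rank method }L\}.
\]
This is the best lower bound on $f(T)$ that follows from knowing the values of all rank methods on $T$ up to a factor of $3$. We determine it up to a factor $n^{o(1)}$ for every tensor and every monotone subadditive $f$ (Proposition~\ref{prop:cert}). The extreme cases are as follows; $\SR$ denotes slice rank.

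\begin{corollary}[see Corollary~\ref{cor:barriers}]\label{cor:barriers-intro}
As $T$ ranges over $n\times n\times n$ tensors,
\[
 \max_T \SR^{\cert}(T)=\Theta(\sqrt n),\qquad
 \max_T\,(\zeta^\theta)^{\cert}(T)=n^{1-\min_i\theta_i+o(1)},\qquad
 \max_T \AQ^{\cert}(T)=n^{2/3+o(1)}.
\]
\end{corollary}

All three parameters equal $n$ on the diagonal tensor. The second formula shows that estimating ranks cannot approximate any interior support functional. The third shows that it cannot improve Strassen's exponent. The exponent $1-\min_i\theta_i$ also appears in B\"urgisser's study of the lower support functional of generic tensors \cite{Bur90}.

\paragraph{Nonlinear methods and small gaps.}
One can also consider matrices whose entries are forms of degree $d$ in the tensor, as in \cite{DM26}, and one can ask for ranks up to a factor $1-\varepsilon$. In characteristic zero, or in characteristic above $\ceil{2d/\varepsilon}$, this changes our upper bounds by a factor of only $2^{O(d/\varepsilon)}$ (Theorem~\ref{thm:nonlinear}). The exponents in Corollary~\ref{cor:barriers-intro} thus persist while $d/\varepsilon=o(\log n)$, and the implication $1\Rightarrow2$ of Theorem~\ref{thm:duality-intro} persists while $d/\varepsilon=o(N)$. Some condition of this kind is needed, since every polynomial is the determinant of a matrix of affine forms.

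\paragraph{What we do not prove.}
We do not decide whether asymptotic subrank equals asymptotic slice rank. Our results say that rank conditions with slack cannot prove the equality, or any exponent above $2/3$. They do not bound the asymptotic subrank of a generic tensor from above.

\subsection{Technical overview}

The proof of Theorem~\ref{thm:oneshot-intro} has one half about the method and one half about the tensor.

\paragraph{Shrinking the format.}
Suppose that $L$ has rank at most $s$ on every slice. By a theorem of Flanders, the matrices $L(x\otimes\cdot\otimes\cdot)$ are covered by $s$ rows and $s$ columns that depend on $x$. The same holds in the other two modes. So $L(x\otimes y\otimes z)$ is covered in three ways. An entry has only one row and one column, and hence a matrix with three \emph{independent} covers is zero.

We make the covers almost independent by dividing out the covers of $K$ random slices. This is a subspace version of the pinning lemma from statistical physics and correlation rounding \cite{Mon08,RT12}. It costs rank $O(Ks)$ and leaves a method with rank $O(s/K)$ on simple tensors. The barrier of \cite{EGOW18} bounds what is left by $O(ns/K)$, and $K=\sqrt n$ balances the two terms. In Section~\ref{sec:format} we prove a version for unbalanced formats and iterate it. The iteration ends at a format in which one side is about the product of the other two, which is the format of a matrix--vector tensor.

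\paragraph{Saturating the tensor.}
This matrix--vector tensor need not be a restriction of $T$. If it is not, then the values of the bilinear map $T$ on any grid of inputs satisfy a linear dependence. Differentiating this dependence writes $T$ as a sum of three restrictions, each much smaller in one mode. Similar differentiation arguments have been used to compare slice rank with geometric rank \cite{CM22}, and the quadratic bound on geometric rank in terms of subrank \cite{CY25} is a close relative of our splitting step. Repeating the step gives the regularity lemma of Section~\ref{sec:saturated}.

\paragraph{Passing to powers.}
Whether a matrix--vector tensor is an asymptotic restriction of $T$ depends only on the edge functionals of $T$. This follows from a comparison inequality of \cite{ALP26}. Together with Theorem~\ref{thm:oneshot-intro} it gives the duality theorem in Section~\ref{sec:main}. The extension in Section~\ref{sec:nonlinear} uses polarization and an expansion of a Schur complement.

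\section{Preliminaries}

Logarithms are to base $2$. The field $\bbF$ is infinite throughout. For a finite field, one applies the results over its algebraic closure.

\subsection{Tensors}

The \emph{format} of a tensor $T\in U\otimes V\otimes W$ is its triple $(a,b,c)$ of flattening ranks. It does not increase under restriction, and each entry is at most the product of the other two. The restrictions of $T_1\oplus\dots\oplus T_m$ to a given space are exactly the sums $X_1+\dots+X_m$ with $X_i\le T_i$.

We write $\ang n$ for the diagonal tensor and $\ang{e,h,l}=\sum_{i,j,k}x_{ij}y_{jk}z_{ki}$ for matrix multiplication. Up to a permutation of the modes, every matrix--vector tensor is
\[ \ang{\alpha,1,\beta}\cong\sum_{i=1}^\alpha\sum_{j=1}^\beta x_iy_jz_{ij}. \]
We often state a result for this orientation and use it for all three. The following properties come directly from the displayed formula.

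\begin{fact}\label{fact:mv}
\begin{enumerate}
\item Regard $T$ as a bilinear map $U^*\times V^*\to W$. Then $\ang{\alpha,1,\beta}\le T$ if and only if there are $x_1,\dots,x_\alpha\in U^*$ and $y_1,\dots,y_\beta\in V^*$ for which the $\alpha\beta$ vectors $T(x_i,y_j)$ are linearly independent.
\item A tensor whose first two flattening ranks are at most $\alpha$ and $\beta$ is a restriction of $\ang{\alpha,1,\beta}$.
\item $\ang{p\alpha,1,q\beta}\le pq\odot\ang{\alpha,1,\beta}$.
\end{enumerate}
\end{fact}

\subsection{The asymptotic spectrum}

Let $\calX$ be the set of spectral points. We use the following results of Strassen; see also \cite{WZ26}.

\begin{theorem}[\cite{Str88,Str91}]\label{thm:strassen}
\begin{enumerate}
\item $S\lesssim T$ if and only if $\phi(S)\le\phi(T)$ for all $\phi\in\calX$. Moreover, $\AQ(T)=\min_{\phi\in\calX}\phi(T)$.
\item Each $\phi\in\calX$ satisfies $\phi(\ang{e,h,l})=e^{\gamma_1}h^{\gamma_2}l^{\gamma_3}$ for some $\gamma(\phi)\in[0,1]^3$ with $\gamma_1+\gamma_2+\gamma_3\ge2$. Some $\phi\in\calX$ has $\gamma(\phi)=(2/3,2/3,2/3)$.
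\item For every $\theta\in\Theta$, the functional $\zeta^\theta$ is monotone and additive, and $\zeta^\theta(\ang{e,h,l})=e^{1-\theta_2}h^{1-\theta_3}l^{1-\theta_1}$.
\end{enumerate}
\end{theorem}

We also need the following results on the edge, and their versions with the modes permuted.

\begin{theorem}[{\cite[\S8]{ALP26}}]\label{thm:alp}
\begin{enumerate}
\item For $\rho\in[0,1]$, the functional $\zeta^{(\rho,1-\rho,0)}$ is a spectral point with $\gamma=(\rho,1,1-\rho)$. Every spectral point with $\gamma_2=1$ is of this form.
\item Let $\phi\in\calX$ have $\gamma_2>0$, and let $\rho\in[0,1]$ satisfy $1-\gamma_3/\gamma_2\le\rho\le\gamma_1/\gamma_2$. Then $\phi(T)\ge\zeta^{(\rho,1-\rho,0)}(T)^{\gamma_2}$ for every $T$.
\end{enumerate}
\end{theorem}

\subsection{Rank methods}

The function $\mu_L$ is monotone under restriction and subadditive under direct sum. We write $\mu_L(a,b,c)$ for the largest rank of $L$ on a tensor whose format is at most $(a,b,c)$ in each coordinate.

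We regard matrices as elements of $\calR\otimes\calC$. For subspaces $I\subseteq\calR$ and $J\subseteq\calC$, the \emph{quotient} of $L$ by $(I,J)$ is the induced rank method $\overline L$ with values in $(\calR/I)\otimes(\calC/J)$. For every $X$,
\begin{equation}\label{eq:quotient}
 \rk\overline L(X)\le\rk L(X)\le\dim I+\dim J+\rk\overline L(X).
\end{equation}
The pair $(I,J)$ \emph{covers} a matrix if that matrix lies in $I\otimes\calC+\calR\otimes J$, that is, if it vanishes in the quotient.

\begin{lemma}[Peeling]\label{lem:peel}
Let $X_1,\dots,X_k$ lie in the domain of $L_0=L$. Put $r_i=\rk L_{i-1}(X_i)$, and let $L_i$ be the quotient of $L_{i-1}$ by the column and row spaces of $L_{i-1}(X_i)$. Then $L$ has rank at least $\sum_ir_i$ on some linear combination of the $X_i$. Moreover, $\rk L(X)\le2\sum_ir_i+\rk L_k(X)$ for every $X$.
\end{lemma}

\begin{proof}
The second claim is \eqref{eq:quotient}. For the first, induction gives a combination $X'$ of $X_2,\dots,X_k$ with $s\coloneq\rk L_1(X')\ge r_2+\dots+r_k$. In suitable bases,
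\[ L(X_1+tX')=\begin{pmatrix}\mathrm{Id}_{r_1}+tA&tB\\ tC&tD\end{pmatrix},\qquad D=L_1(X'). \]
Adjoin the first $r_1$ rows and columns to a nonsingular $s\times s$ submatrix $D'$ of $D$. The resulting minor is $t^s(\det D'+O(t))$, so it is nonzero for some $t\in\bbF$.
\end{proof}

Taking $k=2$, with $X_1$ of maximal rank, recovers a classical fact \cite{Fla62}.

\begin{corollary}\label{cor:flanders}
A linear space of matrices of rank at most $s$ is covered by a single pair $(I,J)$ with $\dim I,\dim J\le s$.
\end{corollary}

Peeling also trades a large factor in the rank for a direct sum.

\begin{lemma}[Boosting]\label{lem:boost}
Let $\kappa\geq 1$, and suppose that $\mu_L(T)\le\kappa\,\mu_L(G)$ for every rank method $L$. Then $\mu_L(\ceil\kappa\odot G)\ge\frac13\mu_L(T)$ for every rank method $L$.
\end{lemma}

\begin{proof}
Put $R=\mu_L(T)$ and $k=\ceil\kappa$. Apply Lemma~\ref{lem:peel}, choosing each $X_i\le G$ so that $r_i=\mu_{L_{i-1}}(G)$. The hypothesis for $L_{i-1}$ gives $r_i\ge(R-2\sum_{j<i}r_j)/\kappa$. If $\sum_{i\le k}r_i<R/3$, then every $r_i$ exceeds $R/(3\kappa)$, which is a contradiction. So $\sum_ir_i\ge R/3$. Every linear combination of the $X_i$ is a restriction of $k\odot G$.
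\end{proof}

\section{Shrinking the format}\label{sec:format}

The goal of this section is the following inequality.

\begin{theorem}\label{thm:shrink}
Let $K_1,K_2,K_3$ be positive integers with $K_iK_j\ge\max(a,b,c)$ for all $i\ne j$. Then every rank method $L$ satisfies
\[ \mu_L(a,b,c)\le100\max\{\mu_L(K_1,b,c),\ \mu_L(a,K_2,c),\ \mu_L(a,b,K_3)\}. \]
\end{theorem}

\subsection{Two lemmas}

The first lemma is the barrier of \cite{EGOW18} for three modes. We include a proof that works in every characteristic.

\begin{lemma}\label{lem:egow}
Let $U,V,W$ have dimension at most $n$. If a rank method $L$ on $U\otimes V\otimes W$ has rank at most $r$ on all simple tensors, then it has rank at most $8nr$ everywhere.
\end{lemma}

\begin{proof}
We may assume that $L(x_0\otimes y_0\otimes z_0)=\mathrm{diag}(\mathrm{Id}_r,0)$ for some simple tensor. Write
\[ L\bigl((x_0+x)\otimes(y_0+y)\otimes(z_0+z)\bigr)=\begin{pmatrix}A&B\\C&D\end{pmatrix} \]
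with $A$ of size $r\times r$. The blocks are polynomials in $(x,y,z)$, and $B$ and $C$ have no constant term. The bound on the rank gives $D=CA^{-1}B$ as formal power series.

Compare the parts of multidegree $(1,1,1)$. On the left we get the lower right block of $L(x\otimes y\otimes z)$. Every term on the right has a factor from $C$ and a factor from $B$, both of positive degree, so one of these two factors has total degree $1$. The columns of the degree-one parts of $C$, as $x,y,z$ vary, span a space $I$ of dimension at most $3nr$. The rows of the degree-one parts of $B$ span a space $J$ with the same bound. Thus $(I,J)$ covers the lower right block of $L(X)$ for all simple $X$, and by linearity for all $X$. Hence $\rk L(X)\le2r+6nr$.
\end{proof}

For subspaces $E,E',P$ of one vector space, define
\[
 h(E\mid P)=\dim(E+P)-\dim P,\qquad i(E;E'\mid P)=h(E'\mid P)-h(E'\mid P+E).
\]
The number $i(E;E'\mid P)$ is the dimension of the intersection of the images of $E$ and $E'$ modulo $P$. For three subspaces, we measure the failure of independence modulo $P$ by
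\[ \Delta(I_1,I_2,I_3\mid P)=2\,i(I_2;I_1+I_3\mid P)+i(I_1;I_3\mid P). \]
We omit $P$ when it is zero.

\begin{lemma}[Three covers]\label{lem:three}
If a matrix is covered by each of $(I_1,J_1)$, $(I_2,J_2)$ and $(I_3,J_3)$, then its rank is at most $\Delta(I_1,I_2,I_3)+\Delta(J_1,J_2,J_3)$.
\end{lemma}

\begin{proof}
Divide $\calR$ by $E=I_2\cap(I_1+I_3)$. The image of $I_2$ now meets the image of $I_1+I_3$ trivially, and the images of $I_1$ and $I_3$ meet in dimension at most $i(I_1;I_3)+\dim E$. Divide by this intersection too. We have removed at most $\Delta(I_1,I_2,I_3)$ dimensions, and the three images are independent. Do the same in $\calC$. By \eqref{eq:quotient}, it remains to show that the matrix is zero when both triples are independent.

In that case write $\calR=I_0\oplus I_1\oplus I_2\oplus I_3$ and $\calC=J_0\oplus J_1\oplus J_2\oplus J_3$. The $k$-th cover forces the component in $I_u\otimes J_v$ to vanish unless $k\in\{u,v\}$. For any $u$ and $v$, some $k\in\{1,2,3\}$ differs from both.
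\end{proof}

\subsection{Pinning}

\begin{proof}[Proof of Theorem~\ref{thm:shrink}]
Put $n=\max(a,b,c)$, and let $\sigma$ be the maximum on the right-hand side of the theorem. Restrict $L$ to a space $U\otimes V\otimes W$ of dimensions at most $(a,b,c)$ that contains a tensor attaining $\mu_L(a,b,c)$.

\emph{Step 1: making the slices small.}
Call a tensor in $x\otimes V\otimes W$, for $x\in U$, a slice in the first mode. While some such slice has rank greater than $\sigma/K_1$ in the current quotient, divide by its column and row spaces. A linear combination of $K_1$ of these slices has format at most $(K_1,b,c)$. By Lemma~\ref{lem:peel}, the process therefore stops in fewer than $K_1$ steps, and it removes at most $\sigma$ dimensions from each of $\calR$ and $\calC$.

Repeat this for the other two modes. We obtain a quotient $L'$ that has rank at most $\sigma/K_k$ on every slice in mode $k$, and $\rk L(X)\le6\sigma+\rk L'(X)$ for all $X$. By Corollary~\ref{cor:flanders}, for each $x\in U$ we can fix a pair $(I_x,J_x)$ of dimensions at most $\sigma/K_1$ that covers $L'(x\otimes V\otimes W)$. Fix pairs $(I_y,J_y)$ for $y\in V$ and $(I_z,J_z)$ for $z\in W$ in the same way, with bounds $\sigma/K_2$ and $\sigma/K_3$.

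\emph{Step 2: making the covers almost independent.}
Choose a finite set $\Omega\subset\bbF$ with more than $33\dim\calR$ elements. Below, a random vector has independent uniform coordinates in $\Omega$. Take independent random vectors $x,x_1,\dots,x_{K_1}\in U$, $y,y_1,\dots,y_{K_2}\in V$ and $z\in W$, and put
\[ P_{s,t}=I_{x_1}+\dots+I_{x_s}+I_{y_1}+\dots+I_{y_t}. \]
Define $Q_{s,t}$ in the same way from the spaces $J$. Both have dimension at most $2\sigma$.

The triples $(x,z,P_{s,t}+I_y)$ and $(x,z,P_{s,t+1})$ have the same distribution. So for each fixed $s$ the following sum telescopes:
\[
 \sum_{t=0}^{K_2-1}\bbE\,i(I_y;I_x+I_z\mid P_{s,t})
 \le\bbE\,h(I_x+I_z\mid P_{s,0})\le\frac\sigma{K_1}+\frac\sigma{K_3}.
\]
Likewise, for each fixed $t$,
\[ \sum_{s=0}^{K_1-1}\bbE\,i(I_x;I_z\mid P_{s,t})\le\frac\sigma{K_3}. \]
Now let $s\in\{0,\dots,K_1-1\}$ and $t\in\{0,\dots,K_2-1\}$ be independent and uniform. Since $K_iK_j\ge n$,
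\[
 \bbE\,\Delta(I_x,I_y,I_z\mid P_{s,t})\le\frac{2\sigma}{K_1K_2}+\frac{2\sigma}{K_2K_3}+\frac{\sigma}{K_1K_3}\le\frac{5\sigma}n.
\]
The same bound holds for the spaces $J$ modulo $Q_{s,t}$. Fix $s$, $t$ and the vectors $x_i,y_j$ so that the sum of the two quantities has expectation at most $10\sigma/n$ over $(x,y,z)$. Let $L''$ be the quotient of $L'$ by $(P_{s,t},Q_{s,t})$. Lemma~\ref{lem:three} gives
\[ \bbE_{x,y,z}\rk L''(x\otimes y\otimes z)\le10\sigma/n. \]

\emph{Step 3: bounding the remainder.}
Let $r$ be the largest rank of $L''$ on a simple tensor. Some $r\times r$ minor of $L''(x\otimes y\otimes z)$ is a nonzero polynomial of degree $3r\le3\dim\calR$. By the Schwartz--Zippel lemma, it is nonzero with probability at least $10/11$. Hence $r\le11\sigma/n$, and Lemma~\ref{lem:egow} bounds the rank of $L''$ by $88\sigma$. Altogether, $L$ has rank at most $6\sigma+4\sigma+88\sigma\le100\sigma$.
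\end{proof}

\subsection{Iteration}

\begin{proposition}\label{prop:iterate}
Let $1\le a,b,c\le n$ and $\Lambda\ge16$. For every rank method $L$ there are positive integers $a'\le a$, $b'\le b$ and $c'\le c$ such that the product of the two smallest is at most $\Lambda$ times the largest, and
\[ \mu_L(a,b,c)\le100^{12\log n/\log\Lambda}\,\mu_L(a',b',c'). \]
\end{proposition}

\begin{proof}
Order the modes so that $a\le b\le c$, and put $E=ab/c$. If $E\le\Lambda$, stop. Otherwise apply Theorem~\ref{thm:shrink} with
\[ K_1=\ceil{a/\sqrt E},\qquad K_2=\ceil{b/\sqrt E},\qquad K_3=\ceil{c/\sqrt E}. \]
All pairwise products are at least $ab/E=c$. Each of $a,b,c$ is at least $E$, so each $K_i$ is at most $2/\sqrt E$ times the side that it replaces. At the cost of a factor $100$, we pass to a format whose product of sides is smaller by a factor of at least $\sqrt\Lambda/2\ge\Lambda^{1/4}$. That product starts at no more than $n^3$, so there are at most $12\log n/\log\Lambda$ steps.
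\end{proof}

\section{Saturated tensors}\label{sec:saturated}

\subsection{Splitting}

\begin{lemma}\label{lem:split}
If $\ang{\alpha,1,\beta}\not\le T$, then $T=T_1+T_2+T_3$, where each $T_k$ is a restriction of $T$, and the $k$-th flattening rank of $T_k$ is at most $\alpha-1$, $\beta-1$ and $\alpha\beta-1$ for $k=1,2,3$, respectively.
\end{lemma}

\begin{proof}
Regard $T$ as a bilinear map $U^*\times V^*\to W$, and order the cells of the $\alpha\times\beta$ grid lexicographically. Choose $x_1,\dots,x_\alpha$ and $y_1,\dots,y_\beta$ so that the vectors $T(x_l,y_k)$ are independent on the longest possible initial segment of cells. By Fact~\ref{fact:mv}, this segment is not the whole grid. Let $(i,j)$ be the next cell, and let $W_0$ be the span of the vectors on the segment. Then $\dim W_0\le\alpha\beta-1$.

Replace $x_i$ and $y_j$ by variables $x$ and $y$. The vectors on the segment stay independent on a Zariski open neighborhood of $(x_i,y_j)$. By maximality, $T(x,y)$ lies in their span there. Cramer's rule gives rational functions $\lambda_k,\nu_l,\tau_{lk}$ of $(x,y)$, regular at $(x_i,y_j)$, such that
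\[
 T(x,y)=\sum_{k<j}\lambda_k\,T(x,y_k)+\sum_{l<i}\nu_l\,T(x_l,y)+\sum_{l<i,\ k\ne j}\tau_{lk}\,T(x_l,y_k).
\]
Substitute $x=x_i+s\xi$ and $y=y_j+t\eta$, and take the coefficient of $st$. The vectors $T(x_i,y_k)$ for $k<j$ and $T(x_l,y_k)$ for $l<i$ belong to $W_0$. Therefore
\[
 T(\xi,\eta)\equiv T(A\xi,\eta)+T(\xi,B\eta)\pmod{W_0},
\]
where
\[
 A\xi=\sum_{l<i}(\partial_\xi\nu_l)\,x_l,\qquad B\eta=\sum_{k<j}(\partial_\eta\lambda_k)\,y_k,
\]
and the derivatives are taken at $(x_i,y_j)$. The maps $A$ and $B$ are linear, of ranks at most $\alpha-1$ and $\beta-1$. Let $\pi$ be a projection of $W$ onto $W_0$. Then
\[ T_1=(1-\pi)T(A\,\cdot,\cdot),\qquad T_2=(1-\pi)T(\cdot,B\,\cdot),\qquad T_3=\pi T \]
have the required properties.
\end{proof}

\subsection{The regularity lemma}

\begin{definition}
Let $\Lambda\ge2$ be an integer. A nonzero tensor $T$ of format $(a,b,c)$ is \emph{$\Lambda$-saturated} if $\ang{\alpha,1,\beta}\le T$ whenever
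\[ \alpha\le\ceil{a/\Lambda},\qquad\beta\le\ceil{b/\Lambda},\qquad\alpha\beta\le\ceil{c/\Lambda}, \]
and the same holds after every permutation of the modes.
\end{definition}

\begin{theorem}\label{thm:regularity}
A nonzero tensor $T$ with flattening ranks at most $n$ is a sum of at most $3^{3\log n/\log\Lambda}$ restrictions of $T$ that are $\Lambda$-saturated.
\end{theorem}

\begin{proof}
If $T$ is not saturated, apply Lemma~\ref{lem:split} to a missing matrix--vector tensor. Since $\ceil{u/\Lambda}-1<u/\Lambda$, each of the three summands has one flattening rank that is smaller by a factor greater than $\Lambda$, and the others do not increase. Discard zero summands and repeat on the rest. The product of the flattening ranks is between $1$ and $n^3$, so the recursion has depth at most $3\log n/\log\Lambda$.
\end{proof}

We will use saturation in the following form.

\begin{lemma}\label{lem:fit}
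Let $T$ be $\Lambda$-saturated of format $(a,b,c)$. Suppose that $\alpha\le a$, $\beta\le\min(b,c)$ and $\alpha\beta\le\Lambda c$. Then $\ang{\alpha,1,\beta}\le2\Lambda^3\odot M$ for some matrix--vector tensor $M\le T$.
\end{lemma}

\begin{proof}
Put $\alpha'=\ceil{\alpha/(2\Lambda^2)}$, $\beta'=\ceil{\beta/\Lambda}$ and $M=\ang{\alpha',1,\beta'}$. Fact~\ref{fact:mv} gives $\ang{\alpha,1,\beta}\le2\Lambda^3\odot M$. Clearly $\alpha'\le\ceil{a/\Lambda}$ and $\beta'\le\ceil{b/\Lambda}$. If $\alpha'=1$, then $\alpha'\beta'\le\ceil{c/\Lambda}$ because $\beta\le c$. Otherwise $\alpha'\le\alpha/\Lambda^2$, and so $\alpha'\beta'\le\alpha\beta/\Lambda^2\le c/\Lambda$. In both cases $M\le T$.
\end{proof}

\section{Main theorem}\label{sec:main}

In this section, $n\ge2$ bounds the flattening ranks of the nonzero tensor under discussion, and $\Lambda=2^{\ceil{\sqrt{\log n}}+3}$. Thus $\Lambda\ge16$ and $\log n/\log\Lambda\le\sqrt{\log n}$.

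\subsection{A single copy}

\begin{theorem}\label{thm:oneshot}
For every $T$ and every rank method $L$, some matrix--vector tensor $M\le T$ satisfies $\mu_L(T)\le2^{O(\sqrt{\log n})}\mu_L(M)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:regularity} and subadditivity, some $\Lambda$-saturated $T'\le T$ has $\mu_L(T)\le3^{3\sqrt{\log n}}\mu_L(T')$. Let $(a,b,c)$ be its format, and take $(a',b',c')$ from Proposition~\ref{prop:iterate}. Permute the modes so that $c'$ is the largest of these three numbers. By Fact~\ref{fact:mv},
\[
 \mu_L(T')\le\mu_L(a,b,c)\le100^{12\sqrt{\log n}}\mu_L(a',b',c')\le100^{12\sqrt{\log n}}\mu_L(\ang{a',1,b'}).
\]
We have $a'\le a$, $b'\le\min(b,c)$ and $a'b'\le\Lambda c$. Lemma~\ref{lem:fit} gives a matrix--vector tensor $M\le T'$ with $\mu_L(\ang{a',1,b'})\le2\Lambda^3\mu_L(M)$.
\end{proof}

The edge functionals obey the same inequality. This is a single-copy counterpart of their description by matrix multiplication capacity in \cite{ALP26}.

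\begin{lemma}\label{lem:edge-oneshot}
For every $T$ and every $\theta\in\partial\Theta$, some matrix--vector tensor $M\le T$ satisfies $\zeta^\theta(T)\le2^{O(\sqrt{\log n})}\zeta^\theta(M)$.
\end{lemma}

\begin{proof}
As before, we may replace $T$ by a $\Lambda$-saturated restriction, of format $(a,b,c)$. By symmetry, let $\theta=(\rho,1-\rho,0)$ and $a\le b$. Then
\[
 \zeta^\theta(T)\le\zeta^\theta(\ang{a,1,b})=a^\rho b^{1-\rho}\le\zeta^\theta(\ang{1,a,\ceil{b/a}}).
\]
The last tensor has format $(a,\,a\ceil{b/a},\,\ceil{b/a})$, where $\ceil{b/a}\le\min(b,c)$ and $a\ceil{b/a}\le2b$. Apply Lemma~\ref{lem:fit} with the second and third modes exchanged.
\end{proof}

In the other direction, rank methods detect matrix--vector restrictions. For $M=\ang{\alpha,1,\beta}$, let $L_M$ be the flattening of $\bbF^\alpha\otimes\bbF^\beta\otimes\bbF^{\alpha\beta}$ along the third mode. It takes values in square matrices of size $\alpha\beta$, and $\mu_{L_M}(M)=\alpha\beta$. We define $L_M$ for the other orientations by symmetry.

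\begin{lemma}\label{lem:detect}
Let $M$ be a matrix--vector tensor and $0<\delta\le1$. If $\mu_{L_M}(S)\ge\delta\,\mu_{L_M}(M)$, then $M\le\ceil{4/\delta}^2\odot S$.
\end{lemma}

\begin{proof}
Let $M=\ang{\alpha,1,\beta}$, $\alpha'=\ceil{\delta\alpha/4}$ and $\beta'=\ceil{\delta\beta/4}$. By Fact~\ref{fact:mv}, it suffices to show that $\ang{\alpha',1,\beta'}\le S$. If this fails, the three summands from Lemma~\ref{lem:split} give
\[ \mu_{L_M}(S)\le(\alpha'-1)\beta+\alpha(\beta'-1)+(\alpha'\beta'-1). \]
Write $\alpha'\beta'-1=(\alpha'-1)\beta'+(\beta'-1)$. Each of the resulting four terms is less than $\delta\alpha\beta/4$, which contradicts the hypothesis.
\end{proof}

\subsection{Duality}

For nonzero tensors, write $S\sqsubseteq T$ if there is a sequence $\kappa_N=2^{o(N)}$ such that $\mu_L(S^{\otimes N})\le\kappa_N\mu_L(T^{\otimes N})$ for all $N$ and all rank methods $L$.

\begin{theorem}\label{thm:duality}
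We have $S\sqsubseteq T$ if and only if $\zeta^\theta(S)\le\zeta^\theta(T)$ for every $\theta\in\partial\Theta$. A spectral point is monotone for $\sqsubseteq$ if and only if it is an edge functional.
\end{theorem}

\begin{proof}
Suppose that $S\sqsubseteq T$, with $\kappa_N\ge1$, and let $\theta\in\partial\Theta$. Lemma~\ref{lem:edge-oneshot} gives a matrix--vector tensor $M\le S^{\otimes N}$ with $\zeta^\theta(S)^N\le2^{O(\sqrt N)}\zeta^\theta(M)$. Since $\mu_{L_M}(T^{\otimes N})\ge\mu_{L_M}(M)/\kappa_N$, Lemma~\ref{lem:detect} gives $M\le\ceil{4\kappa_N}^2\odot T^{\otimes N}$. Thus $\zeta^\theta(S)^N\le2^{o(N)}\zeta^\theta(T)^N$, and so $\zeta^\theta(S)\le\zeta^\theta(T)$.

Conversely, assume all the edge inequalities. By Theorem~\ref{thm:oneshot}, it suffices to prove that
\begin{equation}\label{eq:goal}
 M\le2^{o(N)}\odot T^{\otimes N}\quad\text{uniformly over matrix--vector tensors }M\le S^{\otimes N}.
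\end{equation}
By symmetry, we consider only $M=\ang{1,\alpha,\beta}$.

We first show that $\phi(M)\le\phi(T)^N$ for every $\phi\in\calX$. Exchanging the first and third modes if necessary, assume that $\gamma_3\le\gamma_2$. Theorem~\ref{thm:strassen} gives $\gamma_2>0$ and $\gamma_2\le\gamma_1+\gamma_3$. So Theorem~\ref{thm:alp} applies with $\rho=1-\gamma_3/\gamma_2$. For $\theta=(\rho,1-\rho,0)$ we obtain
\[
 \phi(M)=\alpha^{\gamma_2}\beta^{\gamma_3}=\zeta^\theta(M)^{\gamma_2}\le\zeta^\theta(S)^{N\gamma_2}\le\zeta^\theta(T)^{N\gamma_2}\le\phi(T)^N.
\]
In other words, $(\log\alpha,\log\beta)/N$ belongs to
\[ \Pi=\{(u,v)\in\bbR_{\ge0}^2 : \gamma_2(\phi)u+\gamma_3(\phi)v\le\log\phi(T)\text{ for all }\phi\in\calX\}. \]
This set is closed under decreasing the coordinates. It is bounded, as the second flattening rank shows.

Fix an integer $k\ge1$. There are finitely many integer pairs $(i,j)\in k\Pi$, and for each of them Strassen duality gives $\ang{1,2^i,2^j}\lesssim T^{\otimes k}$. With $q=\floor{N/k}$, we therefore have
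\[ \ang{1,2^{iq},2^{jq}}\le2^{o(N)}\odot T^{\otimes N} \]
uniformly over these pairs. Take $i=\floor{(k/N)\log\alpha}$ and $j=\floor{(k/N)\log\beta}$. Then $\alpha\le2^{iq+i+N/k}$, and similarly for $\beta$. By Fact~\ref{fact:mv}, $M\le2^{2N/k+o(N)}\odot T^{\otimes N}$, where the error term depends only on $k$ and $T$. As $k$ is arbitrary, \eqref{eq:goal} follows.

For the last assertion, let $\phi$ be a spectral point that is not an edge functional. By Theorem~\ref{thm:alp}, $g\coloneq\max_i\gamma_i(\phi)<1$. Put
\[ T=\ang{m,1,1}\oplus\ang{1,m,1}\oplus\ang{1,1,m}. \]
Every edge functional is at least $m$ on $T$, so $\ang m\sqsubseteq T$. But $\phi(T)\le3m^g<\phi(\ang m)$ for large $m$.
\end{proof}

\subsection{What can be certified}

For a parameter $f$, let $f^\flat(T)$ be the maximum of $f(M)$ over the matrix--vector tensors $M\le T$. Let $T^\flat$ be the direct sum of all matrix--vector tensors $M\le T$ whose dimensions are powers of two. It has at most $3(1+\log n)^2$ summands. Every matrix--vector restriction of $T$ is a restriction of $4\odot T^\flat$. Theorem~\ref{thm:oneshot} and Lemma~\ref{lem:boost} therefore give an integer $m=2^{O(\sqrt{\log n})}$ such that
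\begin{equation}\label{eq:mimic}
 \mu_L(m\odot T^\flat)\ge\tfrac13\mu_L(T)\quad\text{for every rank method }L.
\end{equation}
So a single tensor imitates $T$ for all methods at once.

\begin{proposition}\label{prop:cert}
If $f$ is nonnegative, monotone and subadditive under direct sum, then
\[ \tfrac1{144}f^\flat(T)\le f^{\cert}(T)\le2^{O(\sqrt{\log n})}f^\flat(T). \]
\end{proposition}

\begin{proof}
The upper bound follows by evaluating $f$ on the tensor in \eqref{eq:mimic}. For the lower bound, let $S$ satisfy $\mu_L(S)\ge\frac13\mu_L(T)$ for all $L$. By Lemma~\ref{lem:detect}, every matrix--vector tensor $M\le T$ is a restriction of $144\odot S$.
\end{proof}

\begin{corollary}\label{cor:barriers}
Let $T$ have flattening ranks at most $n$.
\begin{enumerate}
\item For every $\phi\in\calX$ we have $\phi^{\cert}(T)\le n^{\max_i\gamma_i(\phi)+o(1)}$, and for every $\theta\in\Theta$ we have $(\zeta^\theta)^{\cert}(T)\le n^{1-\min_i\theta_i+o(1)}$.
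\item $\AQ^{\cert}(T)\le n^{2/3+o(1)}$.
\item $\SR^{\cert}(T)\le300\ceil{\sqrt n}$.
\end{enumerate}
For $T=\ang n$, the first two items are tight up to the factor $n^{o(1)}$, and the third is tight up to a constant factor.
\end{corollary}

\begin{proof}
A matrix--vector restriction $\ang{\alpha,1,\beta}$ of $T$ has $\alpha\beta\le n$. So $\phi^\flat(T)\le n^{\max_i\gamma_i}$. Equality holds for $T=\ang n$, which restricts to each of $\ang{n,1,1}$, $\ang{1,n,1}$ and $\ang{1,1,n}$. The same reasoning applies to $\zeta^\theta$. Proposition~\ref{prop:cert} now gives the first item and its tightness.

For the second item, bound $\AQ$ by a spectral point with $\gamma=(2/3,2/3,2/3)$. For tightness, let $S$ satisfy $\mu_L(S)\ge\frac13\mu_L(\ang n)$ for all $L$. Every $\phi\in\calX$ has $\max_i\gamma_i\ge2/3$, so $\phi(S)\ge n^{2/3}/144$. Hence $\AQ(S)\ge n^{2/3}/144$.

For the third item, let $K=\ceil{\sqrt n}$ and $G=\ang{K,1,n}\oplus\ang{n,1,K}\oplus\ang{1,n,K}$. Every tensor of format at most $(K,n,n)$, $(n,K,n)$ or $(n,n,K)$ is a restriction of $G$. Theorem~\ref{thm:shrink} gives $\mu_L(T)\le100\mu_L(G)$ for all $L$. By Lemma~\ref{lem:boost}, $\SR^{\cert}(T)\le\SR(100\odot G)\le300K$. For tightness, put $q=\floor{\sqrt n}$. Then $\ang q\le\ang{q,1,q}\le\ang n$, and $\SR(\ang q)=q$ by Tao's lemma \cite{Tao16}. Apply Proposition~\ref{prop:cert}.
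\end{proof}

The upper bound in the third item also holds for every parameter bounded by slice rank, such as geometric rank.

\section{Nonlinear methods and small gaps}\label{sec:nonlinear}

A \emph{method of degree $d$} is a matrix $P$ whose entries are homogeneous polynomials of degree $d\ge1$ on a space of tensors. We define $\mu_P$ by the same formula as $\mu_L$. The next theorem transfers any comparison that holds for all linear methods. Its last step follows the approximation scheme for commutative rank of Bl\"aser, Jindal and Pandey \cite{BJP18}.

\begin{theorem}\label{thm:nonlinear}
Let $\kappa\geq1$, and suppose that $\mu_L(T)\le\kappa\,\mu_L(G)$ for every rank method $L$. Let $d\ge1$ and $0<\varepsilon<1$, put $\ell=\ceil{2d/\varepsilon}$, and assume that $\bbF$ has characteristic zero or greater than $\ell$. Then there is an integer $m=\ceil\kappa\,2^{O(\ell)}$ such that
\[ \mu_P(m\odot G)\ge(1-\varepsilon)\,\mu_P(T) \]
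for every method $P$ of degree $d$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:boost}, we may replace $G$ by $\ceil\kappa\odot G$ and assume that $\mu_L(G)\ge\frac13\mu_L(T)$ for all linear $L$.

\emph{Step 1: polarization.}
We claim that every method $Q$ of degree $j\le\ell$ satisfies
\begin{equation}\label{eq:polar}
 \mu_Q(T)\le6^j\mu_Q(j\odot G).
\end{equation}
The map
\[ \widetilde Q(X_1,\dots,X_j)=\sum_{E\subseteq\{1,\dots,j\}}(-1)^{j-|E|}\,Q\Bigl(\sum_{i\in E}X_i\Bigr) \]
is multilinear, and $\widetilde Q(X,\dots,X)=j!\,Q(X)$ with $j!\ne0$ in $\bbF$. Start from a tensor $X\le T$ that attains $\mu_Q(T)$. With all but one argument fixed, $\widetilde Q$ is a rank method. So we can replace the arguments one at a time by restrictions of $G$, losing a factor of at most $3$ each time. The final matrix is a signed sum of $2^j$ values of $Q$ on restrictions of $j\odot G$. This proves \eqref{eq:polar}.

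\emph{Step 2: a stage of slow growth.}
Put $R=\mu_P(T)$ and $r_m=\mu_P(m\odot G)$, with $r_0=0$. Let
\[ \Gamma=\sum_{j=1}^\ell(j+1)6^j,\qquad k=\ceil{2\Gamma/\varepsilon}. \]
Then $k\ell=2^{O(\ell)}$, and we will show that $r_{k\ell}\ge(1-\varepsilon)R$. We may assume that $r_{k\ell}<R$. Then some $m\in\{0,\ell,\dots,(k-1)\ell\}$ has $\eta\coloneq r_{m+\ell}-r_m\le R/k$.

Put $r=r_m$, and choose $X_0\le m\odot G$ and bases so that $P(X_0)=\mathrm{diag}(\mathrm{Id}_r,0)$. Write
\[
 P(X_0+X)=\begin{pmatrix}A&B\\C&D\end{pmatrix},\qquad \Sigma(X)=D-CA^{-1}B=\sum_{j\ge1}\Sigma_j(X),
\]
where $\Sigma$ is a formal power series and $\Sigma_j$ is its homogeneous part of degree $j$.

Let $X\le\ell\odot G$. Then $X_0+tX\le(m+\ell)\odot G$ for all $t\in\bbF$, so $\Sigma(tX)$ has rank at most $\eta$ over $\bbF(\!(t)\!)$. By the Smith normal form, it is a product of two matrices over $\bbF[\![t]\!]$ with inner dimension $\eta$. Its coefficient $\Sigma_j(X)$ therefore has rank at most $(j+1)\eta$. Now \eqref{eq:polar} gives
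\begin{equation}\label{eq:coeff}
 \mu_{\Sigma_j}(T)\le(j+1)6^j\eta\qquad(1\le j\le\ell).
\end{equation}

\emph{Step 3: comparing the order of vanishing with the degree.}
Choose $X\le T$ with $\rk P(X)=R$, and let $R'$ be the rank of $P(X_0+tX)$ over $\bbF(t)$. The coefficient of $t^d$ in this matrix is $P(X)$, so $R'\ge R$. The matrix $\Sigma(tX)$ has rank $s=R'-r$. Take a nonsingular $s\times s$ submatrix of it.

By \eqref{eq:coeff}, the columns of $\Sigma_1(X),\dots,\Sigma_\ell(X)$ span a space of dimension at most $\Gamma\eta$. After row operations over $\bbF$, all but at most $\Gamma\eta$ rows of our submatrix are thus divisible by $t^{\ell+1}$. Its determinant vanishes to order at least $(\ell+1)(s-\Gamma\eta)$ at $t=0$. Multiplying this determinant by $\det A$ gives a nonzero $R'\times R'$ minor of $P(X_0+tX)$, which is a polynomial of degree at most $dR'$. Hence $(\ell+1)(s-\Gamma\eta)\le dR'$, and
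\[
 r_{k\ell}\ge r=R'-s\ge\Bigl(1-\frac d{\ell+1}\Bigr)R'-\Gamma\eta\ge\Bigl(1-\frac\varepsilon2\Bigr)R-\frac\varepsilon2R. \qedhere
\]
\end{proof}

We apply the theorem to the tensor $T^\flat$, to the tensor $G$ from the proof of Corollary~\ref{cor:barriers}, and to the powers in Theorem~\ref{thm:duality}.

\begin{corollary}
Let $\bbF$ have characteristic zero, let $d\ge1$, and let $0<\varepsilon<1$.
\begin{enumerate}
\item For every $n\times n\times n$ tensor $T$ there are tensors $S_1$ and $S_2$ with $\mu_P(S_i)\ge(1-\varepsilon)\mu_P(T)$ for all methods $P$ of degree $d$, such that
\[ \SR(S_1)\le2^{O(d/\varepsilon)}\sqrt n,\qquad\AQ(S_2)\le2^{O(\sqrt{\log n}+d/\varepsilon)}\,n^{2/3}. \]
\item Let $S$ and $T$ be nonzero, with $\zeta^\theta(S)\le\zeta^\theta(T)$ for all $\theta\in\partial\Theta$. Let $d$ and $\varepsilon$ depend on $N$, with $d/\varepsilon=o(N)$. Then there is a sequence $m_N=2^{o(N)}$ such that $\mu_P(m_N\odot T^{\otimes N})\ge(1-\varepsilon)\mu_P(S^{\otimes N})$ for all methods $P$ of degree $d$.
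\end{enumerate}
\end{corollary}

Polarization is the only step in the paper that depends on the characteristic. We leave open whether it can be avoided, and whether the picture extends to more modes.

\begin{question}
Does Theorem~\ref{thm:nonlinear} hold in every characteristic? For tensors with at least four modes, which spectral points are monotone for the relation $\sqsubseteq$?
\end{question}

\end{document}
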